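\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
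\newcommand{\cV}{\mathcal{V}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Van}{\mathrm{Van}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Variety Evasive Subspace Families\\ from a Derandomized Lefschetz Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Variety evasive subspace families for all varieties of a given degree must be exponentially large once the degree and the dimension are both large. Guo asked whether small explicit families exist for varieties that are specified by computations instead. We construct them for varieties cut out by any number of equations, each of which is a product of depth-$4$ circuits with bounded top fan-in and bottom fan-in.

Our main theorem is a derandomized Lefschetz theorem, valid in every characteristic. It gives an explicit family of polynomially many subspaces of constant dimension such that, for each of these varieties, restriction to most members preserves the low-degree cohomology of its complement.

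As applications, we obtain evasive families and Noether normalization in bounded codimension, a derandomized Bertini theorem that tests absolute irreducibility of these circuits over $\Q$ in deterministic polynomial time, and a pseudorandom generator with logarithmic seed length for bounded depth-$4$ circuits over fields of polynomial size. We also obtain polynomial-size hitting sets, over every field, for bounded sums of products of such circuits.
\end{abstract}

\section{Introduction}

A hitting set for a class of polynomials is a set of points that is not contained in the zero set of any nonzero member. Constructing small hitting sets is the black-box version of polynomial identity testing (PIT). Guo \cite{Guo24} extended this problem from points and hypersurfaces to subspaces and varieties. One wants a short list of subspaces, most of which meet any given variety from a class in the dimension that a general subspace would.

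The existing constructions \cite{Guo24,AG26} treat the class of all varieties of degree at most $d$. In $\proj^n$, a family of $t$-subspaces for this class needs at least $\binom{d+n-t}{d}$ members \cite{Guo24}, which is exponential when $t$ is constant and $d=n$. Yet varieties of this kind, with small codimension and large degree, are exactly the ones that arise from arithmetic circuits. The first two open problems in \cite{Guo24} ask for evasive families for computationally defined varieties, and for derandomizations of further non-explicit results in algebraic geometry.

We address both problems for the circuit class studied in that paper. The non-explicit result that we derandomize is the Lefschetz theorem on general linear sections. It controls the dimension of a section, the number of its components, and the number of its points over a finite field.

\subsection{Varieties Defined by Depth-4 Circuits}

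Let $\F$ be an algebraically closed field of characteristic $p\geq 0$. Varieties may be reducible, and $\cV(f_1,\dots,f_m)$ denotes the common zero set of $f_1,\dots,f_m$. The empty set has dimension $-\infty$ and codimension $\infty$.

\begin{definition}[Evasive family {\cite{Guo24}}]
A $t$-subspace $W\subseteq\proj^n$ \emph{evades} a variety $V$ if $\dim(V'\cap W)\leq\dim V'+t-n$ for every irreducible component $V'$ of $V$. A collection of $t$-subspaces is \emph{$(\cF,\eps)$-evasive} if each $V\in\cF$ is evaded by all but an $\eps$-fraction of its members.
\end{definition}

A \emph{$\Sigma\Pi\Sigma\Pi(k,\delta)$ circuit} computes a sum of at most $k$ products of polynomials of degree at most $\delta$. We call the latter its \emph{bottom polynomials}. It is convenient to fix the bottom polynomials and consider everything that can be built from them.

\begin{definition}\label{def:class}
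Let $Q=(Q_1,\dots,Q_s)$ be a tuple of nonzero polynomials in $\F[X_1,\dots,X_n]$ of degree at most $\delta$. A \emph{$Q$-monomial} is a product $Q_1^{e_1}\cdots Q_s^{e_s}$ with all $e_j\geq0$.
\begin{itemize}
\item $\cC_k(Q)$ is the set of polynomials $P(T_1,\dots,T_k)$, where $T_1,\dots,T_k$ are $Q$-monomials and $P\in\F[Y_1,\dots,Y_k]$ is arbitrary.
\item $\cC_k^\times(Q)$ is the set of finite products of members of $\cC_k(Q)$.
\item $\cF_k(Q)$ is the family of subvarieties of $\aff^n$ defined by subsets of $\cC_k^\times(Q)$.
\end{itemize}
\end{definition}

Thus $\cC_k(Q)$ contains every $\Sigma\Pi\Sigma\Pi(k,\delta)$ circuit with bottom polynomials among $Q_1,\dots,Q_s$. The family $\cF_k(Q)$ is closed under finite unions and intersections. There is no bound on the degrees, on the number of factors, or on the number of equations.

\subsection{Our Results}

The parameters $k,\delta,c,t$ are constants, and the exponents in $\poly(\cdot)$ depend on them. A family is \emph{explicit} if it is computed deterministically in time polynomial in the stated size bound (and $\log p$, if $p>0$). Its coefficients are rational if $p=0$, and lie in a finite field of size polynomial in that bound and $p$ otherwise. Cohomology means \'etale cohomology. Over $\mathbb C$ it agrees with singular cohomology.

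\begin{theorem}[Main Theorem]\label{thm:main}
Fix $k,\delta,c\geq1$ and let $r=4c+1+2k(3c+1)$. For $n>r$, $s\geq1$, and $\eps\in(0,1)$, there is an explicit family $\cH$ of $\poly(n,s,1/\eps)$ affine $r$-subspaces of $\aff^n$ with the following property. For every $Q$ as in Definition~\ref{def:class}, all but an $\eps$-fraction of $W\in\cH$ are such that, for every $V\in\cF_k(Q)$ and every prime $\ell\neq p$, the restriction map
\[
H^i(\aff^n\setminus V,\Z/\ell)\longrightarrow H^i(W\setminus V,\Z/\ell)
\]
is bijective for $i<c$ and injective for $i=c$.
\end{theorem}

\begin{rem}
One subspace serves all of the infinitely many varieties in $\cF_k(Q)$, and $|\cH|$ does not depend on their degrees. The family itself is simple: its members are parametrized by the points of a hitting set for polynomials of constant degree. That constant comes from a constructibility theorem, and we do not estimate it.
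\end{rem}

We give four applications. None of their statements involves cohomology.

\subsubsection{Evasive Families and Noether Normalization}

Let $\cF(n,s,d)$ be the family of subvarieties of $\proj^n$ defined by homogeneous members of $\cC_k^\times(Q)$ of degree at most $d$, where $Q$ ranges over all $s$-tuples of nonzero polynomials of degree at most $\delta$ in $n+1$ variables.

\begin{theorem}\label{thm:evasive}
Fix $k,\delta,t$. For $n>t$, there is an explicit family of $\poly(n,s,d,1/\eps)$ $t$-subspaces of $\proj^n$ such that, for every $V\in\cF(n,s,d)$, all but an $\eps$-fraction of its members $W$ satisfy
\[
\dim(V\cap W)\leq\dim V+t-n.
\]
In particular, the family is evasive, with error $\eps$, for the equidimensional members of $\cF(n,s,d)$.
\end{theorem}

Projection from a center disjoint from $V$ is a finite morphism on $V$. So we obtain the following form of Noether's normalization lemma, which was previously derandomized in bounded codimension and polynomial time for varieties of bounded degree \cite{Guo24}.

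\begin{corollary}
Fix $k,\delta,t$. There is an explicit list of $\poly(n,s,d,1/\eps)$ linear projections such that, for every $V\in\cF(n,s,d)$ of codimension $t+1$, all but an $\eps$-fraction of them induce a surjective finite morphism $V\to\proj^{n-t-1}$.
\end{corollary}

\subsubsection{Derandomizing Bertini's Theorem}

\begin{theorem}\label{thm:bertini}
Fix $k,\delta$ and $t\geq1$, and let $\cH$ be the family of Theorem~\ref{thm:main} with $c=2t+1$. For every $Q$, all but an $\eps$-fraction of $W\in\cH$ have the following properties.
\begin{enumerate}[(1)]
\item If $V\in\cF_k(Q)$ has codimension $e\leq t$, then $V\cap W$ has codimension $e$ in $W$, and $V$ and $V\cap W$ have the same number of irreducible components of codimension $e$. If $\codim V>t$, then $V\cap W$ has codimension greater than $t$ in $W$.
\item If $p=0$, then $F\in\cC_k^\times(Q)$ is irreducible if and only if $F|_W$ is irreducible.
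\end{enumerate}
Consequently, absolute irreducibility of $\Sigma\Pi\Sigma\Pi(k,\delta)$ circuits over $\Q$ can be decided deterministically from black-box access, in time polynomial in $n$, the size, the degree, and the bit-length of the coefficients.
\end{theorem}

For comparison, the deterministic factorization algorithm of \cite{BKRSS25} applies to all circuits of constant depth but takes subexponential time.

\subsubsection{Pseudorandom Generators}

A pseudorandom generator has to reproduce the whole distribution of values of a polynomial, whereas a hitting set only has to find one nonzero value.

\begin{theorem}\label{thm:prg}
Fix $k,\delta$. There is a constant $C$ such that for every prime power $q\geq(2nsd/\eps)^C$ the following holds. There is a generator $G$ with outputs in $\F_q^n$ and seed length $O(\log q)$, computable in polynomial time given $\F_q$, such that for every $\Sigma\Pi\Sigma\Pi(k,\delta)$ circuit $F$ over $\F_q$ of degree at most $d$ with at most $s$ bottom polynomials, the distribution of $F$ on the output of $G$ is $\eps$-close in statistical distance to its distribution on a uniform point of $\F_q^n$.
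\end{theorem}

The seed length is optimal up to a constant factor, since $F=X_1$ already requires $\Omega(\log q)$ bits for $\eps\leq1/2$. Generators for all polynomials of degree $d$, such as those of \cite{Bog05,DV22}, necessarily use $\Omega(\log\binom{n+d}{d})$ bits.

\subsubsection{Polynomial Identity Testing}

\begin{theorem}\label{thm:pit}
Fix $k,\delta$. In every characteristic, there is an explicit hitting set of size $\poly(n,s,d)$ for the $n$-variate polynomials of degree at most $d$ that are sums of at most $k$ products of $\Sigma\Pi\Sigma\Pi(k,\delta)$ circuits, with at most $s$ bottom polynomials in total.
\end{theorem}

These are depth-$6$ circuits in which both upper product layers have unbounded fan-in. They include all $\Sigma\Pi\Sigma\Pi(k,\delta)$ circuits, so the non-Sylvester--Gallai hypothesis of \cite{Gup14,Guo24} is not needed. The published polynomial-time algorithms for that subclass cover $k=3$ \cite{PS21,GOS25,GW25,Guo26}, and $\delta=2$ in characteristic zero \cite{GOSSS26}. For general $k,\delta$, the algorithm of \cite{DDS21} takes quasipolynomial time and needs zero or large characteristic.

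\begin{rem}[What is not proved]
We do not treat unbounded bottom degree, or a further layer of unbounded products. For a variety whose components have different dimensions, Theorem~\ref{t\string hm:evasive}'s inequality concerns the variety as a whole and not each component. We also do not show that multiplicities of factors are preserved. Section~\ref{sec:open} discusses these limits.
\end{rem}

\subsection{Proof Overview}

Call a subspace $W$ \emph{$c$-connected} on an open set $U$ if restriction from $U$ to $U\cap W$ is bijective on $H^i$ for $i<c$ and injective on $H^c$. The proof establishes this for larger and larger classes of open sets.

\paragraph{Arrangements of bottom polynomials.}
On a subspace of constant dimension, the $Q_j$ lie in a vector space of constant dimension. Hence the Euler characteristic of the complement of $\cV(\prod_jQ_j)$ in that subspace is determined by subtuples of $Q$ of constant size. There are polynomially many subtuples, so a hitting set for constant degree gives a flag of subspaces with generic Euler characteristics. Vanishing cycles form a perverse sheaf, and this turns the numerical equalities into connectivity. The argument also allows coefficients twisted by multiplicative characters.

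\paragraph{A bounded number of products.}
Let $T=(T_1,\dots,T_m)$ be $Q$-monomials. A character of $T$ is a product of characters of the $Q_j$, so the previous step applies to it. Fourier inversion on the multiplicative group then compares every fiber of $T$ with its section by $W$. This handles a bounded number of depth-$4$ circuits, with a loss depending only on $m$.

\paragraph{Unboundedly many circuits.}
Subvarieties of high codimension do not affect cohomology in low degree. We use this to show that, for the complement of a union of hypersurfaces, low-degree classes and the relations among them come from subcollections of bounded size. This is done separately on $\aff^n$ and on $W$, so the individual strata on the two sides need not correspond. Intersections of hypersurfaces then follow from Mayer--Vietoris.

\subsection{Other Related Work}

Reducing PIT to a constant number of variables goes back, for depth $3$, to Karnin and Shpilka \cite{KS11} and Saxena and Seshadhri \cite{SS12}. Theorem~\ref{thm:pit} is proved by preserving transcendence degree, following \cite{BMS13,ASSS16}. We detect algebraic independence by cup products of Kummer classes, a standard device from Milnor $K$-theory, in place of the Jacobian. Building generators by restriction to subspaces of constant dimension is due to Bogdanov \cite{Bog05}.

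The geometric tools are classical. Lefschetz theorems for hypersurface complements are due to Zariski and Hamm--L\^e \cite{HL73}. Detecting vanishing cycles by Euler characteristics is a familiar method; see \cite{Lau81}, and \cite{DP03} for Euler characteristics of generic sections. Lemma~\ref{lem:mellin} is an elementary form of the inversion property of the Mellin transform of Gabber and Loeser \cite{GL96}. Lemma~\ref{lem:bounded} is in the spirit of multivariate partial fractions \cite{Lei78}. Our contribution is to combine these into an explicit construction whose size is independent of the degree.

\paragraph{Organization of the paper.}
Section~\ref{sec:pre} collects the results that we cite. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and the applications in Section~\ref{sec:app}. Section~\ref{sec:open} lists open problems.

\section{Preliminaries and Notations}\label{sec:pre}

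Write $[s]=\{1,\dots,s\}$ and $\Gm=\aff^1\setminus\{0\}$.

\subsection{Two Explicit Constructions}

\begin{lemma}[{\cite{KS01}; see \cite[Section~2.1]{Guo24}}]\label{lem:hit}
For fixed $D$, there is an explicit collection of $\poly(m,1/\eps)$ points of $\F^m$ such that every nonzero polynomial of degree at most $D$ vanishes on at most an $\eps$-fraction of them.
\end{lemma}

\begin{lemma}[{\cite[Section~3.3]{Guo24}}]\label{lem:guo}
For fixed $t<r$, there is an explicit family of $\poly(\Delta,1/\eps)$ $t$-subspaces of $\proj^r$ that is evasive, with error $\eps$, for all varieties of degree at most $\Delta$.
\end{lemma}

Here the degree of a variety is the sum of the degrees of its components. The second construction is an application of the first to Chow forms. Both can be carried out over any field whose number of elements exceeds a fixed polynomial in the size bound.

\subsection{Preliminaries on \'Etale Cohomology}

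Fix a prime $\ell\neq p$. The coefficient field $\Lambda$ is $\Z/\ell$ or its algebraic closure. In the latter case, each sheaf is defined over a finite subfield. Tate twists are ignored over separably closed fields, and cohomology is unchanged by extensions of such fields. A \emph{tame character sheaf} is a rank one local system of finite order prime to $p$, where the last condition is vacuous if $p=0$.

We use Poincar\'e duality, proper and smooth base change, and the projection formula freely \cite{Mil80,Del77}, together with the following facts.

\begin{enumerate}[(E1)]
\item \emph{Purity and vanishing} \cite[Chapter~VI]{Mil80}. Let $Y$ be closed of codimension $e$ in a smooth connected variety $X$. Then $H^i_Y(X,\Lambda)=0$ for $i<2e$, and $\dim H^{2e}_Y(X,\Lambda)$ is the number of components of $Y$ of codimension $e$. An affine variety of dimension $m$ has $H^i=0$ for $i>m$. Any variety of dimension $m$ has $H^i_c=0$ for $i>2m$.

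\item \emph{Euler characteristics.} The compactly supported Euler characteristic $\chi_c$ of a variety is additive and independent of $\ell$. It is a constructible function in families of finite type over $\Z$; apply constructibility of $R^if_!$ \cite{Del77} with $\ell=2$ and $\ell=3$. If $L$ is a tame character sheaf on $X$, then $\chi_c(X,L)=\chi_c(X)$; see \cite{Ill81}, or apply \cite[Theorem~3.2]{DL76} to the associated cyclic cover.

\item \emph{Grothendieck--Ogg--Shafarevich} \cite[Theorem~V.2.12]{Mil80}. Let $\cG$ be a constructible sheaf on $\Gm$ with no nonzero section of finite support. Then $\chi_c(\Gm,\cG)\leq0$, with equality only if $\cG$ is a local system that is tame at $0$ and $\infty$. The tame fundamental group of $\Gm$ is abelian.

\item \emph{Generic Lefschetz theorem} (Deligne; see \cite[Section~3.4]{Kat93}). Let $U\subseteq\aff^n$ be the complement of a hypersurface and $L$ a local system on $U$. If $W$ is the geometric generic affine subspace of dimension $r$, then $H^i(U,L)\to H^i(U\cap W,L)$ is bijective for $i<r$ and injective for $i=r$.

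Indeed, for $j:U\to\proj^n$, the complex $Rj_*L[n]$ is perverse, and $Rj_*$ commutes with restriction to the generic hyperplane. Apply Artin vanishing \cite[Section~4.1]{BBD82} to the complement of that hyperplane, and iterate.

\item \emph{Vanishing cycles.} A \emph{trait} $S$ will be the spectrum of a strictly henselian excellent discrete valuation ring containing $\F$, with closed point $0$ and geometric generic point $\bar\eta$. For $X$ of finite type over $S$ and a constructible sheaf $\cG$ on $X$, write $\Van(\cG)$ for the complex of vanishing cycles on $X_0$.
\begin{enumerate}[(a)]
\item If $X$ is proper over $S$, there is an exact triangle
\[
R\Gamma(X_0,\cG)\to R\Gamma(X_{\bar\eta},\cG)\to R\Gamma(X_0,\Van(\cG))\to.
\]
The formation of $\Van$ commutes with smooth pullback.
\item Let $j:\cU\to\proj^e_S$ be the complement of a Cartier divisor and $L$ a local system on $\cU$. Then $\Van(j_!L)[e]$ is perverse (Gabber; see \cite[Corollary~4.6]{Ill94}). In particular, if its support is finite, it is concentrated in one degree.
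\item Let $X\to M\times S$ be of finite type, with $M$ a smooth connected variety. Let $S'$ be the strict henselization of $M\times S$ at the generic point $y$ of $M\times\{0\}$. If the pullback of $\cG$ has no vanishing cycles over the trait $S'$, then its vanishing cycles over $S$ are zero at every point above $y$. This is the composition of locally acyclic morphisms \cite[Th.\ finitude, Appendice]{Del77}, since the smooth morphism $M\times S\to S$ is locally acyclic.
\end{enumerate}
\end{enumerate}

\subsection{Connectivity of a Restriction}

Let $\varphi:W\to X$ be a morphism of smooth connected varieties. For an open set $U\subseteq X$ and a local system $L$ on $U$, define the relative complex by the exact triangle
\[
R(U,L)\to R\Gamma(U,L)\to R\Gamma(\varphi^{-1}U,\varphi^*L)\to.
\]

\begin{definition}
The map $\varphi$ is \emph{$c$-connected on $(U,L)$} if $H^i(R(U,L))=0$ for all $i\leq c$. Equivalently, pullback is bijective on $H^i$ for $i<c$ and injective on $H^c$. We omit $L$ when it is the constant sheaf.
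\end{definition}

\begin{lemma}\label{lem:formal}
\begin{enumerate}[(1)]
\item If $\varphi$ is $c$-connected on every intersection of one or more of $U_1,\dots,U_m$, then it is $c$-connected on their union.
\item If $\varphi$ is $c$-connected on $X$ and on $X\setminus Y$, then $H^i_Y(X)\to H^i_{\varphi^{-1}Y}(W)$ is bijective for $i<c$ and injective for $i=c$.
\item Connectivity with coefficients $\Z/\ell$ implies the same connectivity with coefficients $\Z_\ell$ and $\Q_\ell$.
\item The map $\varphi$ is $c$-connected on $(U,L^\vee)$ if and only if the cone of the Gysin map
\[
R\Gamma_c(\varphi^{-1}U,\varphi^*L)[2\dim W]\to R\Gamma_c(U,L)[2\dim X]
\]
has no cohomology in degrees $\geq-c$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use the Mayer--Vietoris spectral sequence for the relative complexes. An intersection of $a$ sets contributes with its degrees raised by $a-1$. For (2), the relative complex with supports is the fiber of $R(X)\to R(X\setminus Y)$. For (3), the groups $H^i(R(U,\Z_\ell))$ are finitely generated, and their reductions modulo $\ell$ inject into $H^i(R(U,\Z/\ell))$. For (4), the cone is the Poincar\'e dual of $R(U,L^\vee)$.
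\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Fix $r$, $\delta$, and a tuple $Q=(Q_1,\dots,Q_s)$ as in Definition~\ref{def:class}, with $n>r$. Put $N=\binom{r+\delta}{\delta}$. For $J\subseteq[s]$, let
\[
U_J=\aff^n\setminus\cV\Big(\prod_{j\in J}Q_j\Big).
\]

\subsection{Good Affine Maps}\label{sec:good}

An $n\times(e+1)$ matrix $A$ with columns $a_0,\dots,a_e$ defines the affine map
\[
\varphi_A:\aff^e\to\aff^n,\qquad z\mapsto a_0+z_1a_1+\dots+z_ea_e.
\]
Deleting the last columns restricts $\varphi_A$ to a coordinate subspace.

For $e\leq r$ and $m\leq N$, consider the affine space over $\Z$ whose points are $m$-tuples $(f_1,\dots,f_m)$ of polynomials of degree at most $\delta$ in $e$ variables. The dimension of the span of the $f_i$ is a constructible function on this space. So is $\chi_c(\cV(f_1,\dots,f_m))$, by (E2). Hence there is a finite set $\cL_{e,m}$ of integer polynomials in the coefficients of the $f_i$ such that both numbers depend only on which members of $\cL_{e,m}$ vanish. These sets depend only on $r$ and $\delta$.

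Let $\cD_e(Q)$ consist of those polynomials in the entries of an $n\times(e+1)$ matrix $A$ that have the form
\[
P\big((Q_j\circ\varphi_A)_{j\in I}\big),\qquad I\subseteq[s],\quad |I|\leq N,\quad P\in\cL_{e,|I|},
\]
and are not identically zero over $\F$.

\begin{definition}
Let $e\leq r$. An affine map $\varphi_A:\aff^e\to\aff^n$, defined over any extension field of $\F$, is \emph{good} if for each $e'\leq e$, no member of $\cD_{e'}(Q)$ vanishes at the first $e'+1$ columns of $A$.
\end{definition}

Goodness is a nonempty Zariski open condition on $A$.

\begin{lemma}\label{lem:family}
There is an explicit collection of $\poly(n,s,1/\eps)$ matrices of size $n\times(r+1)$ and rank $r+1$ such that, for every $Q$, all but an $\eps$-fraction of them define good maps.
\end{lemma}

\begin{proof}
The sets $\cD_e(Q)$ contain $O(s^N)$ polynomials in total, and their degrees are bounded in terms of $r$ and $\delta$. Add one $(r+1)\times(r+1)$ minor of $A$ to them. Apply Lemma~\ref{lem:hit} with error $\eps/O(s^N)$ and take a union bound. Finally, discard the matrices of smaller rank. They were counted as failures, so this does not increase the fraction of failures.
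\end{proof}

\begin{lemma}\label{lem:euler}
For fixed $e\leq r$ and $J\subseteq[s]$, the number $\chi_c(\varphi^{-1}U_J)$ is the same for all good maps $\varphi:\aff^e\to\aff^n$.
\end{lemma}

\begin{proof}
Let $|I|\leq N$. A member of $\cL_{e,|I|}$ vanishes at $(Q_j\circ\varphi)_{j\in I}$, for a good $\varphi$, exactly when it vanishes there for every affine map. So the rank of this tuple and the Euler characteristic of its zero set do not depend on the good map $\varphi$.

All the polynomials $Q_j\circ\varphi$ lie in a vector space of dimension at most $N$. Therefore the linearly independent subtuples are the same for all good $\varphi$. It follows that an arbitrary $I\subseteq J$ has a subset $I'$ with $|I'|\leq N$ that indexes a basis of the span of $(Q_j\circ\varphi)_{j\in I}$ for every good $\varphi$. The tuples indexed by $I$ and $I'$ have the same zero set. Thus every term of the inclusion--exclusion formula
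\[
\chi_c(\varphi^{-1}U_J)=\sum_{I\subseteq J}(-1)^{|I|}\chi_c\big(\cV(Q_j\circ\varphi:j\in I)\big)
\]
is independent of $\varphi$.
\end{proof}

\subsection{A Lefschetz Theorem for the Bottom Polynomials}

We first show that nothing changes when a generic map degenerates to a good one.

\begin{lemma}\label{lem:novanish}
Let $L$ be a tame character sheaf on $U=U_J$, let $e\leq r$, and let $S$ be a trait. Let $\Phi:\aff^e_S\to\aff^n$ be an affine map with coefficients in $\mathcal O(S)$ whose special fiber is good. Put $\cU=\Phi^{-1}U$, and let $j:\cU\to\proj^e_S$ be the inclusion. Then $\Van(j_!\Phi^*L)=0$.
\end{lemma}

\begin{proof}
Write $\cG=j_!\Phi^*L$. We use induction on $e$, for all traits at once. We first claim that $\Van(\cG)$ has finite support. This is clear for $e=0$.

For $e\geq1$, let $M$ be the variety of injective affine maps $\iota:\aff^{e-1}\to\aff^e$. Each of them extends to projective space, and the evaluation map $\pi:\proj^{e-1}\times M\to\proj^e$ is smooth. Let $y$ and $S'$ be as in (E5c). Composing $\Phi$ with the universal $\iota$ gives an affine map $\Phi':\aff^{e-1}_{S'}\to\aff^n$.

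The special fiber of $\Phi'$ is the composition of $\Phi_0$ with the generic $\iota$. It is good, because goodness is open and holds when $\iota$ is the coordinate inclusion. Over $S'$, the sheaf $\pi^*\cG$ is the sheaf associated with $\Phi'$ in the statement of the lemma. By induction it has no vanishing cycles over $S'$. By (E5c) and (E5a), $\pi^*\Van(\cG)$ is zero above $y$. In other words, $\Van(\cG)$ is zero on a generic hyperplane of $\proj^e$. Such a hyperplane meets every closed set of positive dimension, so the claim follows.

The geometric generic fiber of $\Phi$ is good as well, by openness. By (E5a), (E2), and Lemma~\ref{lem:euler},
\[
\chi(\proj^e,\Van(\cG))=\chi_c(\cU_{\bar\eta},\Phi^*L)-\chi_c(\cU_0,\Phi^*L)=\chi_c(\cU_{\bar\eta})-\chi_c(\cU_0)=0.
\]
By (E5b), the complex $\Van(\cG)$ is concentrated in a single degree. Having finite support and Euler characteristic zero, it is zero.
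\end{proof}

\begin{proposition}\label{prop:bottom}
A good map $\varphi_A:\aff^r\to\aff^n$ is $r$-connected on $(U_J,L)$ for every $J\subseteq[s]$ and every tame character sheaf $L$ on $U_J$.
\end{proposition}

\begin{proof}
Let $A'$ be a matrix of independent indeterminates, and let $\F'$ be an algebraic closure of $\F(A')$. Let $S$ be the strict henselization of $\operatorname{Spec}\F'[\tau]$ at $\tau=0$, and put $\Phi=\varphi_{A+\tau A'}$. The special fiber of $\Phi$ is $\varphi_A$. The entries of $A+\tau A'$ are algebraically independent over $\F$, so (E4) applies to the geometric generic fiber.

Write $f:\cU=\Phi^{-1}U_J\to S$, and suppress $\Phi^*$ on sheaves. By Lemma~\ref{lem:novanish} for $L^\vee$ and (E5a), the specialization maps
\[
\mathrm{sp}:H^{2r-i}_c(\cU_0,L^\vee)\to H^{2r-i}_c(\cU_{\bar\eta},L^\vee)
\]
are isomorphisms.

Let $\alpha\in H^i(U_J,L)$. The morphism $f$ is smooth of relative dimension $r$. Cup product with $\Phi^*\alpha$, followed by the trace, therefore defines a morphism of sheaves $R^{2r-i}f_!L^\vee\to\Lambda$ on $S$. Like any morphism of sheaves, it commutes with specialization. Hence
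\[
\langle\alpha|_{\cU_0},x\rangle=\langle\alpha|_{\cU_{\bar\eta}},\mathrm{sp}(x)\rangle
\qquad\text{for all }x\in H^{2r-i}_c(\cU_0,L^\vee).
\]
By Poincar\'e duality, restriction to $\cU_0$ is restriction to $\cU_{\bar\eta}$ followed by the isomorphism dual to $\mathrm{sp}$. The proposition now follows from (E4).
\end{proof}

\subsection{From Characters to Depth-4 Circuits}

In this subsection, $\Lambda$ is the algebraic closure of $\Z/\ell$. A \emph{test sheaf} on $\aff^1$ is either the constant sheaf or the extension by zero of a tame character sheaf on $\Gm$, possibly the trivial one. A test sheaf on $\aff^m$ is an external tensor product of $m$ such sheaves. We write $\mathsf H^b(K)$ for the cohomology sheaves of a complex $K$.

\begin{lemma}\label{lem:mellin}
Let $K$ be a bounded constructible complex on $\aff^m$ and $a\in\Z$. Suppose that $H^b_c(\aff^m,K\otimes\cT)=0$ for every $b\geq a$ and every test sheaf $\cT$. Then $\mathsf H^b(K)=0$ for every $b\geq a$.
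\end{lemma}

\begin{proof}
First let $m=1$. Suppose that the largest $b$ with $\cG=\mathsf H^b(K)|_{\Gm}\neq0$ satisfies $b\geq a$. For a tame character sheaf $L$ on $\Gm$, consider the spectral sequence
\[
E_2^{u,v}=H^u_c(\Gm,\mathsf H^v(K)\otimes L)\ \Longrightarrow\ H^{u+v}_c(\Gm,K\otimes L),
\]
in which $0\leq u\leq2$. The terms $E_2^{1,b}$ and $E_2^{2,b}$ survive, so they are zero. For the same reason, the differential $E_2^{0,b}\to E_2^{2,b-1}$ is injective.

Its target is the space of coinvariants of the generic stalk of $\mathsf H^{b-1}(K)\otimes L$. This is zero for all but finitely many $L$, and there are infinitely many $L$. Its source is the space of sections of $\cG\otimes L$ with finite support, whose dimension does not depend on $L$. So the source is zero for every $L$.

We conclude that $H^*_c(\Gm,\cG\otimes L)=0$ for all $L$. By (E3), $\cG$ is a tame local system. Its monodromy group is finite and abelian, so it has a quotient $L^\vee$ of rank one. But then $H^2_c(\Gm,\cG\otimes L)\neq0$, a contradiction.

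This proves the assertion on $\Gm$. At the origin, it follows from the exact sequence
\[
H^b_c(\aff^1,K)\to\mathsf H^b(K)_0\to H^{b+1}_c(\Gm,K).
\]

Now let $m>1$, and let $\pi:\aff^m\to\aff^1$ be the last coordinate. For a test sheaf $\cT'$ in the first $m-1$ coordinates, the complex $R\pi_!(K\otimes\cT')$ satisfies the hypothesis on $\aff^1$, by the projection formula. So its stalks vanish in degrees $\geq a$. By proper base change, this says that the restriction of $K$ to each fiber of $\pi$ satisfies the hypothesis on $\aff^{m-1}$. Induction finishes the proof.
\end{proof}

\begin{proposition}\label{prop:fibers}
Let $\varphi:\aff^r\to\aff^n$ be good, and let $T=(T_1,\dots,T_m):\aff^n\to\aff^m$ be given by $Q$-monomials. Then $\varphi$ is $(r-2m)$-connected on $T^{-1}O$ for every open set $O\subseteq\aff^m$.
\end{proposition}

\begin{proof}
Let $K$ be the cone of the Gysin morphism
\[
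R(T\circ\varphi)_!\Lambda[2r]\longrightarrow RT_!\Lambda[2n]
\]
on $\aff^m$. The pullback of a test sheaf $\cT$ under $T$ is the extension by zero of a tame character sheaf $L$ on some $U_J$. Here $J$ indexes the factors of those $T_i$ for which the $i$th factor of $\cT$ is an extension by zero.

By the projection formula, $R\Gamma_c(\aff^m,K\otimes\cT)$ is the cone in Lemma~\ref{lem:formal}(4) for $U_J$ and $L$. It has no cohomology in degrees $\geq-r$, by Proposition~\ref{prop:bottom}. Lemma~\ref{lem:mellin} gives $\mathsf H^b(K)=0$ for $b\geq-r$. By (E1), we get $H^b_c(O,K)=0$ for $b\geq-r+2m$. The complex $R\Gamma_c(O,K)$ is the cone in Lemma~\ref{lem:formal}(4) for $T^{-1}O$ with constant coefficients, and the result follows.
\end{proof}

\subsection{Unboundedly Many Circuits}

The next lemma holds for arbitrary closed subsets. Coefficients are constant throughout this subsection.

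\begin{lemma}\label{lem:bounded}
Let $\varphi:W\to X$ be a morphism of smooth connected varieties, and let $Y_1,\dots,Y_D\subseteq X$ be closed. Suppose that $\varphi$ is $(4c+1)$-connected on $X\setminus\bigcup_{j\in I}Y_j$ for every $I\subseteq[D]$ with $|I|\leq3c+1$. Then $\varphi$ is $c$-connected on $U=X\setminus\bigcup_{j=1}^DY_j$.
\end{lemma}

\begin{proof}
We first describe the low-degree cohomology of $U$ by bounded subcollections, working only on $X$. We then compare $X$ with $W$.

\smallskip\noindent\emph{Step 1: a filtered resolution.}
Choose an injective resolution $\mathcal I$ of $\Lambda$ on $X$. For a closed set $Y$, let $\Gamma_Y$ be the complex of global sections of $\mathcal I$ supported on $Y$. Put $Y_I=\bigcap_{j\in I}Y_j$, with $Y_\emptyset=X$, and define complexes
\[
A_{-1}=\Gamma(U,\mathcal I),\qquad A_m=\bigoplus_{|I|=m}\Gamma_{Y_I}\quad(m\geq0).
\]
Alternating sums of inclusions, and restriction to $U$, give a complex of complexes
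\[
\cdots\to A_1\to A_0\to A_{-1}\to0.
\]

Choose closed sets $X=X_0\supseteq X_1\supseteq\cdots$ such that $X_e\setminus X_{e+1}$ is smooth of pure codimension $e$ or empty, and each of its connected components $\Sigma$ is contained in or disjoint from each $Y_j$. Let $F^eA_m$ consist of the sections supported on $X_e$. This is a finite filtration. For each $\Sigma$, put
\[
E_\Sigma=\Gamma_\Sigma(X\setminus X_{e+1},\mathcal I),\qquad J(\Sigma)=\{j:\Sigma\subseteq Y_j\}.
\]
Sections of an injective sheaf extend from open subsets. Therefore
\[
\gr^eA_\bullet=\bigoplus_{\Sigma\subseteq X_e\setminus X_{e+1}}E_\Sigma\otimes C_\bullet(\Sigma),
\]
where $C_\bullet(\Sigma)$ is a complex of finite-dimensional vector spaces. If $J(\Sigma)\neq\emptyset$, it is the augmented chain complex of the simplex on $J(\Sigma)$, with the $m$-subsets in degree $m$. If $J(\Sigma)=\emptyset$, it is the identity map $\Lambda\to\Lambda$ in degrees $0$ and $-1$. In both cases it is exact, and hence split.

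It follows that each $F^eA_\bullet$ is exact. Put $Z_m=\ker(A_m\to A_{m-1})$, with $Z_{-1}=A_{-1}$, and give it the induced filtration. We obtain exact sequences of complexes
\begin{equation}\label{eq:ses}
0\to F^eZ_m\to F^eA_m\to F^eZ_{m-1}\to0,
\end{equation}
whose graded pieces split as sequences of complexes. Moreover, $\gr^eZ_m$ is a direct sum of copies of the $E_\Sigma$ with $\codim\Sigma=e$. By purity,
\begin{equation}\label{eq:purity}
H^b(F^eZ_m)=0\qquad\text{for }b<2e.
\end{equation}

\smallskip\noindent\emph{Step 2: the connecting maps are nilpotent.}
Let $\partial:H^b(Z_{m-1})\to H^{b+1}(Z_m)$ be the connecting map of \eqref{eq:ses} for $e=0$. Suppose that $x$ comes from $H^b(F^eZ_{m-1})$. Then $\partial x$ comes from a class in $H^{b+1}(F^eZ_m)$. The image of that class in $H^{b+1}(\gr^eZ_m)$ is zero, because the graded sequence splits. So $\partial x$ comes from $H^{b+1}(F^{e+1}Z_m)$.

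Thus, for $x\in H^b(Z_m)$, the class $\partial^ax$ comes from $H^{b+a}(F^aZ_{m+a})$. By \eqref{eq:purity},
\begin{equation}\label{eq:nil}
\partial^a=0\quad\text{on }H^b(Z_m)\quad\text{whenever }a>b.
\end{equation}

\smallskip\noindent\emph{Step 3: bounded subcollections suffice.}
Let $B_m$ be the total complex of $A_m\to\cdots\to A_0$, in which $A_u$ appears as $A_u[u]$. The exact triangle $Z_m[m]\to B_m\to A_{-1}\to$ gives an exact sequence
\[
H^{i+m}(Z_m)\to H^i(B_m)\to H^i(U)\xrightarrow{\ \pm\partial^{m+1}\ }H^{i+m+1}(Z_m).
\]
For $m'\geq m$, the inclusion $B_m\to B_{m'}$ induces a map of these sequences. It is the identity on $H^i(U)$ and $\pm\partial^{m'-m}$ on the first term. Taking $m=i$ and $m'=3i+1$ in \eqref{eq:nil}, we obtain:
\begin{enumerate}[(i)]
\item The map $H^i(B_i)\to H^i(U)$ is surjective.
\item Its kernel maps to zero in $H^i(B_{3i+1})$.
\end{enumerate}

\smallskip\noindent\emph{Step 4: comparison.}
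Carry out the same construction on $W$ for the sets $\varphi^{-1}Y_j$, with its own stratification, and call the resulting complexes $B_m^W$. A map from $\varphi^*\mathcal I$ to the resolution on $W$ preserves supports. So it gives maps $B_m\to B_m^W$ that are compatible with the inclusions and with $H^i(U)\to H^i(\varphi^{-1}U)$.

Let $|I|\leq3c+1$. The complement of $Y_I$ is the union of the sets $X\setminus Y_j$ for $j\in I$. By the hypothesis and Lemma~\ref{lem:formal}(1),(2), the relative complex with supports in $Y_I$ has no cohomology in degrees $\leq4c+1$. It enters the relative complex of $B_m\to B_m^W$ with its degrees lowered by $|I|$. Consequently, for $m\leq3c+1$, the map $H^i(B_m)\to H^i(B_m^W)$ is bijective for $i<c$ and injective for $i=c$.

For $i<c$, this and (i) on $W$ show that $H^i(U)\to H^i(\varphi^{-1}U)$ is surjective. Now let $i\leq c$, and suppose that $\alpha\in H^i(U)$ pulls back to zero. By (i), lift $\alpha$ to $x\in H^i(B_i)$. By (ii) on $W$, the image of $x$ in $H^i(B_{3i+1}^W)$ is zero. By injectivity, its image in $H^i(B_{3i+1})$ is zero. Hence $\alpha=0$.
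\end{proof}

We can now prove the Main Theorem in a form that applies to every good map.

\begin{theorem}\label{thm:good}
Let $r=4c+1+2k(3c+1)$. For every prime $\ell\neq p$, a good map $\varphi:\aff^r\to\aff^n$ is $c$-connected on $\aff^n\setminus V$ for every $V\in\cF_k(Q)$.
\end{theorem}

\begin{proof}
Any $3c+1$ members of $\cC_k(Q)$ are polynomials in a common list of $m=k(3c+1)$ $Q$-monomials $T$. The complement of the union of their zero sets has the form $T^{-1}O$ for an open set $O\subseteq\aff^m$. By Proposition~\ref{prop:fibers}, $\varphi$ is $(4c+1)$-connected on it. The same holds for fewer members. Lemma~\ref{lem:bounded} now shows that $\varphi$ is $c$-connected on $\aff^n\setminus\cV(G)$ for every $G\in\cC_k^\times(Q)$.

These open sets are closed under finite intersections. For $V\in\cF_k(Q)$, the set $\aff^n\setminus V$ is a finite union of them, by Noetherianity. Apply Lemma~\ref{lem:formal}(1).
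\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cH$ consist of the images of the maps in Lemma~\ref{lem:family}, and apply Theorem~\ref{thm:good}. The definition of goodness involves neither $V$ nor $\ell$.
\end{proof}

\section{Applications}\label{sec:app}

In each application, $r$ is the constant of Theorem~\ref{thm:good} for the indicated $c$.

\subsection{Dimension and Irreducibility}

\begin{proof}[Proof of Theorem~\ref{thm:bertini}]
We prove (1) and (2) for the image $W$ of any injective good map, with $c=2t+1$.

By Theorem~\ref{thm:good} and Lemma~\ref{lem:formal}(2), we have $H^i_V(\aff^n)\cong H^i_{V\cap W}(W)$ for $i\leq2t$. By (E1), the first nonzero degree on either side is twice the codimension, and the dimension in that degree is the number of components of that codimension. This proves (1).

For (2), the case of constant $F$ is clear. Otherwise, by (1), $F|_W$ is nonconstant and has as many distinct irreducible factors as $F$. If $F$ is reducible, then it has two distinct factors or is a proper power, and the same is then true of $F|_W$.

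Suppose that $F$ is irreducible. Then $F|_W=h^\mu$ with $h$ irreducible. For every prime $\ell$, the Kummer class of $F$ in $H^1(\aff^n\setminus\cV(F),\Z/\ell)$ is nonzero, since $F$ is not an $\ell$th power. By injectivity, its restriction to $W\setminus\cV(F)$ is nonzero. Hence $\ell\nmid\mu$ for every $\ell$, and $\mu=1$.

For the algorithm, take $\eps=1/3$. Interpolate $F|_W$ for each $W\in\cH$ from polynomially many evaluations. Test each restriction using Kaltofen's deterministic absolute irreducibility test for dense polynomials \cite{Kal85}, and output the majority answer. If $n\leq r$, apply that test to $F$ itself.
\end{proof}

\subsection{Variety Evasive Subspace Families}

\begin{proof}[Proof of Theorem~\ref{thm:evasive}]
Take $c=2\max\{t,1\}+1$. By B\'ezout's inequality \cite{Hei83}, a subvariety of $\proj^m$ defined by forms of degree at most $d$ has degree at most $d^m$. So Lemma~\ref{lem:guo} suffices if $n\leq r$. Assume $n>r$.

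Apply Lemma~\ref{lem:family} in $n+1$ variables with error $\eps/2$. The columns of each matrix $A$ span an $r$-subspace $W_A\subseteq\proj^n$. In each $W_A\cong\proj^r$, take the family of Lemma~\ref{lem:guo} with $\Delta=d^r$ and error $\eps/2$. The resulting collection of $t$-subspaces is explicit and has the stated size.

Fix a nonempty $V\in\cF(n,s,d)$, and let $\widehat V\subseteq\aff^{n+1}$ be its affine cone. Suppose that $\varphi_A$ is good. Goodness is open, so $\varphi_{Ag}$ is good for a general $g\in\mathrm{GL}_{r+1}$. The map $\varphi_{Ag}$ parametrizes the complement of a general hyperplane in $W_A$, and $\varphi_{Ag}^{-1}(\widehat V)$ is identified with a dense subset of $V\cap W_A$. Part (1) of Theorem~\ref{thm:bertini}, which was proved for every injective good map, gives
\[
\codim_{W_A}(V\cap W_A)\geq\min\{\codim V,\ t+1\}.
\]
The variety $V\cap W_A$ has degree at most $d^r$. Hence all but an $\eps/2$-fraction of the chosen $t$-subspaces $W\subseteq W_A$ satisfy
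\[
\dim(V\cap W)\leq t-\min\{\codim V,\ t+1\}.
\]
If $\codim V\leq t$, this is the required inequality. Otherwise it says that $V\cap W$ is empty. The total error is at most $\eps$. When $V$ is equidimensional, the inequality for $V$ implies the inequality for each of its components.
\end{proof}

\subsection{Pseudorandom Generators}

We need two more results. Let $U$ be a smooth variety of pure dimension $m$ over $\F_q$, and write $H^i(U)$ for its geometric cohomology with coefficients $\Q_\ell$. The trace formula and Poincar\'e duality give
\begin{equation}\label{eq:trace}
\frac{|U(\F_q)|}{q^m}=\sum_i(-1)^i\operatorname{Tr}\big(\mathrm{Fr}^{-1}\mid H^i(U)\big),
\end{equation}
where $\mathrm{Fr}$ is the geometric Frobenius. By Deligne's theorem \cite{Del80}, the eigenvalues in the $i$th term have absolute value at most $q^{-i/2}$.

By Katz's theorem \cite{Kat01}, the compactly supported Betti numbers of a subvariety of $\aff^m$ defined by $a$ equations of degree at most $\Delta$ sum to at most $6\cdot2^a(a\Delta+3)^{m+1}$.

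Let $U$ be the complement of a hypersurface of degree at most $d$ in an affine space. By (E4), $H^i(U)$ injects into the cohomology of a generic section of dimension $i$. That section is a smooth hypersurface of degree at most $d+1$ in $\aff^{i+1}$. Therefore
\begin{equation}\label{eq:betti}
\dim H^i(U)\leq12(d+4)^{i+2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:prg}]
Take $c=4$. If $n\leq r$, output a uniform point. Otherwise, choose $C$ so large that the collection in Lemma~\ref{lem:family}, with error $\eps/2$, can be defined over $\F_q$ and has at most $q$ members, and so that $q\geq48(d+4)^6/\eps$. The generator picks a matrix $A$ from this collection and a uniform $z\in\F_q^r$, and outputs $\varphi_A(z)$. Its seed length is $O(\log q)$.

Fix a nonconstant circuit $F$ and a matrix $A$ with $\varphi_A$ good. For $a\in\F_q$, we have $F-a\in\cC_k(Q)$. Put $U_a=\aff^n\setminus\cV(F-a)$. By Theorem~\ref{thm:good} and Lemma~\ref{lem:formal}(3), the pullback $H^i(U_a)\to H^i(\varphi_A^{-1}U_a)$ is an isomorphism for $i\leq3$. It commutes with Frobenius, since $A$ is defined over $\F_q$.

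Subtract the two instances of \eqref{eq:trace} and use \eqref{eq:betti}. Since $\sqrt q\geq2(d+4)$,
\[
\Big|\Pr_x[F(x)=a]-\Pr_z[F(\varphi_A(z))=a]\Big|
\leq\sum_{i\geq4}24(d+4)^{i+2}q^{-i/2}
\leq\frac{48(d+4)^6}{q^2}.
\]
Summing over $a$ and halving bounds the statistical distance by $24(d+4)^6/q\leq\eps/2$. The remaining matrices $A$ contribute at most $\eps/2$.
\end{proof}

\subsection{Polynomial Identity Testing}

The following standard criterion holds in every characteristic. For an invertible function $u$ on a variety $U$, let $[u]\in H^1(U,\Z_\ell)$ be its Kummer class.

\begin{lemma}\label{lem:symbol}
Let $u_1,\dots,u_t$ be invertible functions on a smooth connected variety $U$. They are algebraically independent over $\F$ if and only if $[u_1]\cup\dots\cup[u_t]\in H^t(U,\Z_\ell)$ is not torsion.
\end{lemma}

\begin{proof}
The class is pulled back along $u:U\to\Gm^t$. If the functions are dependent, then $u$ factors through a hypersurface. This hypersurface is affine of dimension $t-1$, so its $H^t$ is zero by (E1).

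If they are independent, complete them to a transcendence basis $(u,y)$ of $\F(U)$, and let $g=[\F(U):\F(u,y)]$. In the Galois cohomology group $H^t(\F(u,y),\Z/\ell^a)$, the cup product has order $\ell^a$. Indeed, the successive residues along $u_t=0,\dots,u_1=0$ send it to $\pm1$ \cite[Chapters~6--7]{GS06}. By restriction and corestriction, its image in $H^t(\F(U),\Z/\ell^a)$ has order at least $\ell^a/g$. Since $a$ is arbitrary, the class is not torsion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pit}]
Take $c=k$. If $n\leq r$, use a grid with $d+1$ values in each coordinate. Otherwise, take the maps of Lemma~\ref{lem:family} with $\eps=1/2$, and output the images of such a grid in $\aff^r$ under all of them. This gives $\poly(n,s,d)$ points.

Let $F=u_1+\dots+u_m\neq0$, where $m\leq k$ and each $u_i\in\cC_k^\times(Q)$ is nonzero. Choose a good map $\varphi$ from the collection. It suffices to show that $F\circ\varphi\neq0$.

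Put $U=\aff^n\setminus\cV(u_1\cdots u_m)$. By Theorem~\ref{thm:good} and Lemma~\ref{lem:formal}(3), the map $H^i(U,\Z_\ell)\to H^i(\varphi^{-1}U,\Z_\ell)$ is injective for $i\leq k$. Taking $i=0$ shows that $\varphi^{-1}U$ is nonempty.

Reorder the $u_i$ so that $u_1,\dots,u_t$ is a transcendence basis of the domain $R=\F[u_1,\dots,u_m]$. By Lemma~\ref{lem:symbol} and injectivity in degree $t$, the polynomials $u_1\circ\varphi,\dots,u_t\circ\varphi$ are algebraically independent. So the image of $R$ under composition with $\varphi$ is a domain of the same dimension as $R$. A quotient of $R$ by a nonzero prime ideal has smaller dimension. Hence composition with $\varphi$ is injective on $R$, and $F\circ\varphi\neq0$.
\end{proof}

\section{Open Problems and Future Directions}\label{sec:open}

\begin{enumerate}
\item Does Theorem~\ref{thm:pit} hold for every constant depth when all addition gates, except those in the bottom polynomials, have bounded fan-in? To repeat our argument one level higher, it would suffice to prove Theorem~\ref{thm:good} for hypersurface complements with coefficients in tame character sheaves. The proof of Lemma~\ref{lem:bounded} uses coefficients that extend across the hypersurfaces, and does not give this.

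\item Can one also preserve the multiplicities of all factors? This contains a known difficult case of PIT, by the construction in \cite{Kum20}. Let $P_1,\dots,P_m$ have degree $\delta-1$ and not involve the variable $Z$. Then
\[
\prod_{j=1}^m(1-Z^\mu P_j^\mu)-1=-Z^\mu\sum_{j=1}^mP_j^\mu+O(Z^{2\mu})
\]
is a $\Sigma\Pi\Sigma\Pi(2,\delta)$ circuit. Its multiplicity along $Z=0$ tells whether $\sum_jP_j^\mu$ is zero. Polynomial-size hitting sets for such sums were found only recently for linear $P_j$ \cite{BLMSSS26}; see \cite{For15} for higher degree. Similarly, can Theorem~\ref{thm:evasive} be proved for each component of a variety that is not equidimensional?

\item Is there a polynomial-size family of lines that evades $\cV(f,g)$ for all coprime sparse polynomials $f,g$ of polynomial degree? This is the first case with unbounded bottom degree.

\item What are the best exponents in Theorem~\ref{thm:main}? The dimension $r$ is only $O(kc)$, but our bound on $|\cH|$ also depends on $\binom{r+\delta}{\delta}$ and on the degrees of the polynomials in the sets $\cL_{e,m}$.
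\end{enumerate}

\begin{thebibliography}{BLMSSS26}
\small

\bibitem[AG26]{AG26} R. Andrews and A. Garg. An improved construction of variety-evasive subspace families. arXiv:2605.05621, 2026.

\bibitem[ASSS16]{ASSS16} M. Agrawal, C. Saha, R. Saptharishi, and N. Saxena. Jacobian hits circuits. \emph{SIAM J. Comput.}, 45(4):1533--1562, 2016.

\bibitem[BBD82]{BBD82} A. Beilinson, J. Bernstein, and P. Deligne. Faisceaux pervers. \emph{Ast\'erisque}, 100, 1982.

\bibitem[BKRSS25]{BKRSS25} S. Bhattacharjee, M. Kumar, V. Ramanathan, R. Saptharishi, and S. Saraf. Deterministic factorization of constant-depth algebraic circuits in subexponential time. In \emph{FOCS}, 2025.

\bibitem[BLMSSS26]{BLMSSS26} S. Bhardwaj, F. Lakhani, P. Mukhopadhyay, R. Saptharishi, P. Shastri, and A. K. Sinhababu. Hitting sets from derivations: Waring rank and noncommutative ABPs. arXiv:2609.34436, 2026.

\bibitem[BMS13]{BMS13} M. Beecken, J. Mittmann, and N. Saxena. Algebraic independence and blackbox identity testing. \emph{Inform. and Comput.}, 222:2--19, 2013.

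\bibitem[Bog05]{Bog05} A. Bogdanov. Pseudorandom generators for low degree polynomials. In \emph{STOC}, pages 21--30, 2005.

\bibitem[DDS21]{DDS21} P. Dutta, P. Dwivedi, and N. Saxena. Deterministic identity testing paradigms for bounded top-fanin depth-4 circuits. In \emph{CCC}, 2021.

\bibitem[Del77]{Del77} P. Deligne. \emph{Cohomologie \'etale (SGA $4\frac12$)}. Lecture Notes in Math.\ 569, Springer, 1977.

\bibitem[Del80]{Del80} P. Deligne. La conjecture de Weil II. \emph{Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem[DL76]{DL76} P. Deligne and G. Lusztig. Representations of reductive groups over finite fields. \emph{Ann. of Math.}, 103:103--161, 1976.

\bibitem[DP03]{DP03} A. Dimca and S. Papadima. Hypersurface complements, Milnor fibers and higher homotopy groups of arrangements. \emph{Ann. of Math.}, 158:473--507, 2003.

\bibitem[DV22]{DV22} H. Derksen and E. Viola. Fooling polynomials using invariant theory. In \emph{FOCS}, 2022.

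\bibitem[For15]{For15} M. A. Forbes. Deterministic divisibility testing via shifted partial derivatives. In \emph{FOCS}, 2015.

\bibitem[GL96]{GL96} O. Gabber and F. Loeser. Faisceaux pervers $\ell$-adiques sur un tore. \emph{Duke Math. J.}, 83:501--606, 1996.

\bibitem[GOS25]{GOS25} A. Garg, R. Oliveira, and A. K. Sengupta. Rank bounds and PIT for $\Sigma^3\Pi\Sigma\Pi^d$ circuits via a non-linear Edelstein--Kelly theorem. arXiv:2504.14729, 2025.

\bibitem[GOSSS26]{GOSSS26} A. Garg, R. Oliveira, A. K. Sengupta, N. Shalmon, and A. Shpilka. Rank bounds and polynomial-time PIT for $\Sigma^k\Pi\Sigma\Pi^2$ circuits. In \emph{CCC}, 2026.

\bibitem[GS06]{GS06} P. Gille and T. Szamuely. \emph{Central Simple Algebras and Galois Cohomology}. Cambridge University Press, 2006.

\bibitem[Guo24]{Guo24} Z. Guo. Variety evasive subspace families. \emph{Computational Complexity}, 33, 2024. Preliminary version in CCC 2021.

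\bibitem[Guo26]{Guo26} Z. Guo. A note on deterministic PIT for $\Sigma^{[3]}\Pi\Sigma\Pi^{[\delta]}$ circuits. Preprint, 2026.

\bibitem[Gup14]{Gup14} A. Gupta. Algebraic geometric techniques for depth-4 PIT \& Sylvester--Gallai conjectures for varieties. ECCC TR14-130, 2014.

\bibitem[GW25]{GW25} Z. Guo and S. Wang. Deterministic depth-4 PIT and normalization. arXiv:2504.15143, 2025.

\bibitem[Hei83]{Hei83} J. Heintz. Definability and fast quantifier elimination in algebraically closed fields. \emph{Theoret. Comput. Sci.}, 24:239--277, 1983.

\bibitem[HL73]{HL73} H. A. Hamm and L\^e D. T. Un th\'eor\`eme de Zariski du type de Lefschetz. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 6:317--355, 1973.

\bibitem[Ill81]{Ill81} L. Illusie. Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P. Deligne). \emph{Ast\'erisque}, 82--83:161--172, 1981.

\bibitem[Ill94]{Ill94} L. Illusie. Autour du th\'eor\`eme de monodromie locale. \emph{Ast\'erisque}, 223:9--57, 1994.

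\bibitem[Kal85]{Kal85} E. Kaltofen. Fast parallel absolute irreducibility testing. \emph{J. Symbolic Comput.}, 1:57--67, 1985.

\bibitem[Kat93]{Kat93} N. M. Katz. Affine cohomological transforms, perversity, and monodromy. \emph{J. Amer. Math. Soc.}, 6:149--222, 1993.

\bibitem[Kat01]{Kat01} N. M. Katz. Sums of Betti numbers in arbitrary characteristic. \emph{Finite Fields Appl.}, 7:29--44, 2001.

\bibitem[KS01]{KS01} A. R. Klivans and D. Spielman. Randomness efficient identity testing of multivariate polynomials. In \emph{STOC}, pages 216--223, 2001.

\bibitem[KS11]{KS11} Z. S. Karnin and A. Shpilka. Black box polynomial identity testing of generalized depth-3 arithmetic circuits with bounded top fan-in. \emph{Combinatorica}, 31(3), 2011.

\bibitem[Kum20]{Kum20} M. Kumar. On the power of border of depth-3 arithmetic circuits. \emph{ACM Trans. Comput. Theory}, 12(1), 2020.

\bibitem[Lau81]{Lau81} G. Laumon. Semi-continuit\'e du conducteur de Swan (d'apr\`es P. Deligne). \emph{Ast\'erisque}, 82--83:173--219, 1981.

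\bibitem[Lei78]{Lei78} E. K. Leinartas. Factorization of rational functions of several variables into partial fractions. \emph{Soviet Math. (Iz. VUZ)}, 22(10):35--38, 1978.

\bibitem[Mil80]{Mil80} J. S. Milne. \emph{\'Etale Cohomology}. Princeton University Press, 1980.

\bibitem[PS21]{PS21} S. Peleg and A. Shpilka. Polynomial time deterministic identity testing algorithm for $\Sigma^{[3]}\Pi\Sigma\Pi^{[2]}$ circuits via Edelstein--Kelly type theorem for quadratic polynomials. In \emph{STOC}, pages 259--271, 2021.

\bibitem[SS12]{SS12} N. Saxena and C. Seshadhri. Blackbox identity testing for bounded top-fanin depth-3 circuits: The field doesn't matter. \emph{SIAM J. Comput.}, 41(5):1285--1298, 2012.

\end{thebibliography}
\end{document}
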